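# Gibbs states of the Ising model on the uniform infinite planar quadrangulation

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove an Aizenman–Higuchi theorem for the quenched Ising model on the uniform infinite planar quadrangulation (UIPQ). At any fixed temperature, including the critical one, almost surely every Gibbs state is a mixture of the plus and minus states. The main tool is a deterministic bound, valid on any planar graph, on the number of edges that can feel some boundary condition. It follows from a total positivity test, which reduces the $2^n$ boundary conditions on $n$ vertices to $n^2+1$ dimer partition functions. The bound is of order $n^4$ up to a logarithm, which is borderline for the UIPQ, and we apply it along rare scales at which the map has an unusually short boundary.

## 1 Introduction

The Ising model on random planar maps has mostly been studied in its annealed form, where the map is weighted by the partition function. That model is exactly solvable, and its local limits and interfaces are well understood ([AMS21], [CT20]). In the quenched form one first samples an infinite map and then puts spins on it. No exact solution is known, and much less has been proved. A phase transition was established for Lorentzian triangulations by Krikun and Yambartsev [KY12]. For the UIPQ it follows from the percolation threshold found by Ménard and Nolin [MN14]. The next basic question is to determine the phases.

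On $\mathbb Z^2$, Aizenman [Aiz80] and Higuchi [Hig81] showed that every Gibbs state is a mixture of the plus and minus states, so that no boundary condition can pin an interface. Other proofs and extensions appear in [GH00], [CV12] and [GM23], and they rely on the symmetries of the lattice. Planarity alone is not enough, since hyperbolic lattices carry uncountably many extremal states ([SS90], [DCL25]). For random ferromagnets on $\mathbb Z^2$, the zero-temperature question is the bigeodesic problem of first-passage percolation [New97], whose solution was recently announced in [OAI26]. Raoufi [Rao20] classified the *invariant* Gibbs states on amenable transitive graphs, but states with a pinned interface are not invariant. We are not aware of a classification for any uniform infinite planar map at any temperature in the ordered phase.

In this work we give the classification for the UIPQ at all temperatures. The proof uses no symmetry of the graph, no surface tension and no knowledge of the critical point.

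### 1.1 Definition of the model

**The map.** The UIPQ, denoted by $Q$, is the local limit of uniform rooted planar quadrangulations whose size tends to infinity [Kri05]. It is a locally finite loopless multigraph, drawn in the plane so that every compact set meets finitely many edges.

**The Ising model on a finite graph.** For spins $\sigma\in\{\pm1\}^V$, write $\sigma_A=\prod_{v\in A}\sigma_v$, and $\sigma_e=\sigma_u\sigma_v$ for an edge $e=uv$. On a finite graph $W$ with couplings $J_e>0$, the *free* measure gives $\sigma$ a weight $\exp(\sum_eJ_e\sigma_e)$. Its expectation is $\langle\cdot\rangle^{\mathrm f}_W$. Given a set $B$ of boundary vertices and $\tau\in\{\pm1\}^B$, conditioning on $\sigma|_B=\tau$ defines $\langle\cdot\rangle^\tau_W$. Unless stated otherwise, all couplings equal a fixed $\beta>0$. When they all equal another value, we add it as a subscript.

**Gibbs states.** A finite set $W$ of edges of $Q$ is viewed as a graph. Its boundary $\partial W$ consists of the vertices incident both to an edge in $W$ and to an edge outside $W$. A probability measure $\mu$ on spin configurations of $Q$ is a *Gibbs state* if, for every finite $W$, its conditional law on $W$ given the spins on $\partial W$ and outside $W$ is $\langle\cdot\rangle_W^{\sigma|_{\partial W}}$.

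We use the Griffiths (GKS) inequalities [FV17]. Free and plus correlations are non-negative and non-decreasing in each coupling. They satisfy $\langle\sigma_A\sigma_{A'}\rangle\ge\langle\sigma_A\rangle\langle\sigma_{A'}\rangle$, and $\langle\sigma_A\rangle^+_W\ge|\langle\sigma_A\rangle^\tau_W|$ for every $\tau$. In particular, as $W$ grows, $\langle\sigma_e\rangle^{\mathrm f}_W$ increases to a limit $\langle\sigma_e\rangle^{\mathrm f}$, and $\langle\sigma_e\rangle^+_W$ decreases to a limit $\langle\sigma_e\rangle^+\ge\langle\sigma_e\rangle^{\mathrm f}$. The Gibbs states obtained from constant boundary conditions are denoted by $\mu^+$ and $\mu^-$.

### 1.2 Main results

**Theorem 1 (Gibbs states on the UIPQ).** *Let $\beta>0$. Almost surely, every Gibbs state of the Ising model on $Q$ at inverse temperature $\beta$ equals $p\mu^++(1-p)\mu^-$ for some $p\in[0,1]$.*

**Remark.** The bond percolation threshold of $Q$ is $1/3$ [MN14]. By the usual comparison with the random-cluster model, $\mu^+=\mu^-$ for $\beta<\frac12\log\frac32$, and $\mu^+\ne\mu^-$ for $\beta>\frac12\log2$. Theorem 1 applies at the critical point, although it does not decide whether $\mu^+=\mu^-$ there. The exceptional null set may depend on $\beta$.

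The main ingredient is deterministic. Let $W$ be a finite graph with boundary $B$, and let $0<\lambda<\beta$. For an edge $e$, put
$$\delta_e=\langle\sigma_e\rangle^+_{W,\beta+\lambda}-\langle\sigma_e\rangle^{\mathrm f}_{W,\beta-\lambda}\ \ge 0 .$$
Call $e$ *$\varepsilon$-sensitive* if $\langle\sigma_e\rangle^\tau_W\le\langle\sigma_e\rangle^+_W-\varepsilon$ for some $\tau\in\{\pm1\}^B$. The boundary condition $\tau$ may depend on $e$.

**Theorem 2 (Few edges are sensitive).** *For every $\beta>0$ there is $\kappa=\kappa(\beta)>0$ with the following property. Let $\varepsilon\in(0,1)$ and $\lambda\in(0,\beta)$. Let $W$ be a finite connected loopless plane graph, and let $B$ be a set of $n\ge2$ vertices on its outer face, each of degree at most $\Delta$. Then*
$$\#\{e:\ e\text{ is $\varepsilon$-sensitive and }\delta_e\le\kappa\varepsilon^2\}\ \le\ C(\beta,\varepsilon,\lambda)\,n^4(\Delta+\log n).$$

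**Remark.** The bound does not depend on the size of $W$. To deduce Theorem 1, we need two further facts about the map, Propositions 11 and 12 below. We prove them only for quadrangulations, and make no claim about other random maps.

The proof of Theorem 2 starts from the expansion of two Ising models as a bipartite dimer model, due to Dubédat [Dub11]. Its connection with total positivity was found by Lis [Lis17] and by Galashin and Pylyavskyy [GP20]. We apply a positivity test to the model in which one edge has been given a *negative* weight. This shows that a sensitive edge must be detected by one of $n^2+1$ dimer boundary conditions. A change of measure then shows that each of these detects $O(n^2(\Delta+\log n))$ edges with small $\delta_e$.

In the UIPQ, a region with about $n^4$ edges can typically be cut out along about $n$ vertices ([Kri05], [CMM13]), so Theorem 2 gives nothing at typical scales. We show that infinitely many scales do better by a power of the logarithm. The hypothesis on $\delta_e$ is checked by the fluctuation argument of Aizenman and Wehr [AW90], with the multiplicities of edges as the disorder. An inequality of Lebowitz [Leb77] finishes the proof.

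**Outline.** Section 2 contains the dimer expansion and the reduction to few boundary conditions. Theorem 2 is proved in Section 3. Section 4 constructs the regions with short boundary, and Section 5 shows that the free and plus energies agree. Section 6 proves Theorem 1. The constants $c,C$ may change from line to line.

## 2 Combinatorics of boundary conditions

### 2.1 Expansion of two copies

A *network* is a finite connected loopless graph $\Gamma=(V,E)$ drawn in a closed disk. It meets the circle exactly in $n\ge2$ vertices $z_1,\dots,z_n$, listed counterclockwise and each of degree one. These are its boundary vertices.

Give each edge two real weights $(a_e,b_e)$. Let $w(\sigma)$ be the product of $a_e$ over the edges with $\sigma_e=1$ and of $b_e$ over the other edges. Let $Z_\tau$ be the sum of $w(\sigma)$ over all $\sigma$ with boundary values $\tau$, and let $Z=\sum_\tau Z_\tau$. The *physical* weights are $(a_e,b_e)=(1,e^{-2J_e})$.

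A *configuration* is a pair $(\xi,\eta)$, with $\xi\in\{\pm1\}^V$ and $\eta\subset E$, such that $\xi_e=1$ for all $e\in\eta$. An edge has *type* $1$ if $\xi_e=-1$, type $2$ if $e\in\eta$, and type $0$ otherwise. The weights of the three types are
$$\omega_e(0)=\tfrac12(a_e^2+b_e^2),\qquad\omega_e(1)=a_eb_e,\qquad\omega_e(2)=\tfrac12(a_e^2-b_e^2).\tag{1}$$
For a set $A$ of boundary vertices, define
$$D(\tau,A)=2^{|V|}\sum_{(\xi,\eta)}\ \prod_e\omega_e(\text{type of }e).$$
The sum is over configurations such that $\xi$ has boundary values $\tau$ and $A$ is the set of vertices of odd degree in $\eta$. Note that $D(-\tau,A)=D(\tau,A)$.

**Lemma 3.** *For arbitrary real numbers $\omega_e(t)$,*
$$D(\tau,A)=\sum_{\sigma\sigma'=\tau\text{ on the boundary}}\sigma_A\prod_eu_e(\sigma_e,\sigma'_e),\qquad u_e(s,s')=\begin{cases}\omega_e(1)&s\ne s',\\ \omega_e(0)+s\,\omega_e(2)&s=s'.\end{cases}\tag{2}$$
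*For the weights (1), the product in (2) equals $w(\sigma)w(\sigma')$, and*
$$Z^2=\sum_\tau D(\tau,\emptyset),\qquad 2^nZ_+Z_\tau=\sum_AD(\tau,A),\qquad D(+,\emptyset)=\sum_\tau Z_\tau^2.\tag{3}$$
*These identities hold for any finite graph with any $n$ boundary vertices.*

*Proof.* Put $\xi=\sigma\sigma'$, and expand the product over the edges with $\xi_e=1$. Let $\eta$ be the set of edges at which the term $\sigma_e\omega_e(2)$ is chosen. The sum over $\sigma$ equals $2^{|V|}$ if the odd vertices of $\eta$ form the set $A$, and vanishes otherwise. This proves (2).

For the weights (1), $u_e$ takes the values $a_eb_e$, $a_e^2$ and $b_e^2$, as required. The identities (3) follow, since $\sum_A\sigma_A$ is $2^n$ times the indicator that all boundary spins are $+$. ∎

### 2.2 A positivity test

Let $f_i$ be the face that touches the circle between $z_i$ and $z_{i+1}$. Number the $2n$ boundary corners so that $(z_i,f_{i-1})$ is corner $2i-1$ and $(z_i,f_i)$ is corner $2i$.

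For $I\subset\{1,\dots,2n\}$ with $|I|=n$, set $s_j=(-1)^j$ if $j\in I$, and $s_j=-(-1)^j$ otherwise. Then $\sum_j(-1)^js_j=0$. Hence there is a unique function $h_I$ on the $z_i$ and the $f_i$ which is even on vertices, odd on faces, has minimum $0$ or $1$, and satisfies
$$h_I(f)-h_I(z)=s_j\qquad\text{at each boundary corner }j=(z,f).$$
Its maximum is at most $n+1$. Define
$$\tau_I(z_i)=(-1)^{h_I(z_i)/2},\qquad A_I=\{z_i:\ h_I(f_{i-1})\ne h_I(f_i)\},\qquad D_I=D(\tau_I,A_I).$$

The next lemma is a form of the correspondence of [Dub11] and [GP20].

**Lemma 4.** *For all real $(a_e,b_e)$, the vector $(D_I)_{|I|=n}$ satisfies the Plücker relations. Every $D(\tau,A)$ is either an empty sum or equal to some $D_I$.*

*Proof.* The Plücker relations are polynomial identities in the weights, so we may assume $a_e>b_e>0$.

If all odd vertices of $\eta$ lie on the boundary, then $\eta$ is the set of edges across which some sign function $\zeta$ on the faces changes. This $\zeta$ is unique up to a global sign. Give each corner $(v,f)$ the sign $\xi(v)\zeta(f)$. These signs determine $(\xi,\zeta)$ up to a simultaneous flip. A family of corner signs arises in this way if and only if, around each edge, the four signs are all equal or exactly two consecutive ones are positive. Indeed, the four signs around an edge must have product $1$, and the alternating patterns are those in which both $\xi$ and $\zeta$ change.

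Now build a planar graph $\Gamma^\square$. Replace each edge $e$ by a square with one node for each of the four corners around $e$. The two sides of the square that cross $e$ get weight $\omega_e(1)/\omega_e(0)$, and the two sides parallel to $e$ get weight $\omega_e(2)/\omega_e(0)$. The squares of these two weights sum to $1$. For each inner corner, join its two nodes by a *leg* of weight $1$. For each boundary corner, join its single node to the circle by a leg of weight $1$. The graph $\Gamma^\square$ is bipartite, and the colours alternate along the circle.

Consider the matchings that cover all inner nodes and use exactly the legs of the positive corners. Their total weight factorizes over the squares. The square of $e$ contributes $0$ if the pattern around $e$ is forbidden, and $\omega_e(\text{type of }e)/\omega_e(0)$ otherwise. Hence $D_I$ equals $2^{|V|}\prod_e\omega_e(0)$ times the weighted number of matchings whose set
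$$\{\text{even boundary legs used}\}\cup\{\text{odd boundary legs not used}\}$$
is $I$. For a planar bipartite graph in a disk, these numbers are the maximal minors of an $n\times2n$ matrix (see [Spe16, Theorem 3] and its weighted version). This gives the Plücker relations.

Finally, there are equally many inner nodes of each colour, so the displayed set has $n$ elements for every matching. This gives the second assertion. ∎

**Lemma 5.** *There is a family $\mathcal T$ of $n^2+1$ sets $I$, depending only on $n$, such that for all real $(a_e,b_e)$ the following holds. If $D_I>0$ for all $I\in\mathcal T$, then $D(\tau,A)\ge0$ for all $\tau$ and $A$.*

*Proof.* Let $I_0=\{1,\dots,n\}$ and suppose $D_{I_0}>0$. By the Plücker relations, the ratios $D_I/D_{I_0}$, $I\ne I_0$, are exactly the minors of a real $n\times n$ matrix.

A minor is called initial if it has consecutive rows and consecutive columns and contains the first row or the first column. By the criterion of Gasca and Peña ([GaP92], see also [FZ00]), all minors of an $n\times n$ matrix are positive as soon as its $n^2$ initial minors are. Let $\mathcal T$ consist of $I_0$ and the sets corresponding to initial minors, and apply Lemma 4. ∎

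### 2.3 Reduction to the test boundary conditions

Take physical weights, so that all $\omega_e(t)$ are positive. When $D_I>0$, let $\mathbf P_I$ be the probability measure on configurations with partition function $D_I$. Let $\mathbf P^{\mathrm f}$ be the one with partition function $\sum_\tau D(\tau,\emptyset)=Z^2$. Write $\mathbf P_I(e,t)$ and $\mathbf P^{\mathrm f}(e,t)$ for the probabilities that $e$ has type $t$.

**Proposition 6.** *Assume that $D_I>0$ for all $I\in\mathcal T$. Let $e$ be an edge with $b_e=x\in(0,1)$. Let $\varepsilon'>0$ and $\alpha=\varepsilon'^2(1-x^2)/5$. If*
$$\mathbf P_I(e,t)<\mathbf P^{\mathrm f}(e,t)+\alpha\qquad\text{for all }I\in\mathcal T\text{ and }t\in\{0,1,2\},$$
*then $\langle\sigma_e\rangle^\tau_\Gamma\ge\langle\sigma_e\rangle^{\mathrm f}_\Gamma-2\varepsilon'$ for every $\tau$.*

*Proof.* Let $q_\tau$ and $q$ be the probabilities of $\{\sigma_e=-1\}$ under the boundary condition $\tau$ and under the free measure. Put $\theta=q+\varepsilon'$. We must show $q_\tau\le\theta$, so we may assume $\theta\le1$.

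Replace the weights $(1,x)$ of $e$ by $(\theta,-(1-\theta)x)$, and mark the resulting quantities with a tilde. Then
$$\tilde Z_\tau=(\theta-q_\tau)Z_\tau,\qquad\tilde Z=(\theta-q)Z=\varepsilon'Z.$$
The ratios $r_t=\tilde\omega_e(t)/\omega_e(t)$ satisfy $|r_t|\le(1-x^2)^{-1}$. By the definition of $D_I$ and by (3),
$$\frac{\tilde D_I}{D_I}=\sum_tr_t\,\mathbf P_I(e,t),\qquad\varepsilon'^2=\frac{\tilde Z^2}{Z^2}=\sum_tr_t\,\mathbf P^{\mathrm f}(e,t).$$

The three differences $\mathbf P_I(e,t)-\mathbf P^{\mathrm f}(e,t)$ sum to zero, and at most two of them are positive. Their absolute values therefore sum to at most $4\alpha$. Thus
$$\tilde D_I/D_I\ge\varepsilon'^2-4\alpha/(1-x^2)>0\qquad\text{for all }I\in\mathcal T.$$

Lemma 5 and (3) now give $\tilde Z_+\tilde Z_\tau\ge0$, that is, $(\theta-q_+)(\theta-q_\tau)\ge0$. By GKS, $q_+\le q<\theta$. Hence $q_\tau\le\theta$. ∎

## 3 Counting the sensitive edges

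We now prove Theorem 2. Fix $W$, $B$, $\varepsilon$ and $\lambda$ as in its statement, and set
$$x=e^{-2\beta},\qquad\varepsilon'=\frac\varepsilon6,\qquad\alpha=\frac{\varepsilon'^2(1-x^2)}5,\qquad\kappa=\frac{x^2(1-x^2)}{2880}.$$
Then $\kappa\varepsilon^2=\alpha x^2/16\le\varepsilon'$. Call an edge of $W$ *stable* if $\delta_e\le\kappa\varepsilon^2$.

### 3.1 Adding a collar

The partition functions $D_I$ of a general graph may be tiny or zero. We avoid this by surrounding $W$ with a grid.

Choose one corner in the outer face at each vertex of $B$. Label these vertices $(i,0)$, $i\in\mathbb Z/n\mathbb Z$, in counterclockwise order. Add vertices $(i,r)$ for $1\le r\le n$, and the following edges:

- *radial* edges from $(i,r-1)$ to $(i,r)$ for $1\le r\le n$, with coupling $K=\beta\Delta+2+\frac12\log(n^2/\varepsilon')$;
- *horizontal* edges from $(i,r)$ to $(i+1,r)$ for $1\le r\le n-1$, with coupling $1/n$.

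This gives a network $\Gamma$ with boundary vertices $z_i=(i,n)$. We identify boundary conditions on $\Gamma$ with those on $B$.

**Lemma 7.** *For every $\tau$ and every $e\in W$, we have $|\langle\sigma_e\rangle^\tau_\Gamma-\langle\sigma_e\rangle^\tau_W|\le2\varepsilon'$.*

*Proof.* Suppose the spins at $(i,r-1)$ and $(i,r)$ differ. Flipping the spins at $(i,0),\dots,(i,r-1)$ is injective and multiplies the weight by at least $e^{2K-4-2\beta\Delta}=n^2/\varepsilon'$. So the probability that some radial edge has disagreeing endpoints is at most $\varepsilon'$. Conditionally on the complementary event, the law on $W$ is $\langle\cdot\rangle^\tau_W$. ∎

**Lemma 8.** *For every $I$, we have $D_I\ge e^{-\Lambda}Z^2$, where $\Lambda=C(\beta,\varepsilon)\,n^2(\Delta+\log n)$.*

*Proof.* For $0\le r\le n-1$, let $f_{i,r}$ be the face between columns $i$ and $i+1$ and between levels $r$ and $r+1$. Thus $f_{i,n-1}=f_i$. Define
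$$h(i,r)=\min\{h_I(z_i),2r\},\qquad h(f_{i,r})=\min\{h_I(f_i),2r+1\}.$$
The values at a vertex and at an incident face differ by exactly $1$. Since $0\le h_I\le n+1\le2n-1$, the function $h$ agrees with $h_I$ on the boundary. It equals $0$ on $B$ and $1$ on the faces $f_{i,0}$.

On the collar, put $\xi=(-1)^{h/2}$, and let $\eta$ consist of the edges whose two sides have different heights. If the endpoints of an edge have different heights, then its two sides have the same height. So $(\xi,\eta)$ is a configuration on the collar. It has boundary data $(\tau_I,A_I)$, it satisfies $\xi=+$ on $B$, and no edge of $\eta$ meets $B$. It can therefore be completed by any configuration on $W$ that contributes to $D^W(+,\emptyset)$, where the superscript refers to the graph $W$ with boundary $B$.

The collar has fewer than $2n^2$ edges, and all their weights $\omega_e(t)$ are at least $e^{-C(\Delta+\log n)}$. By (3) and the Cauchy–Schwarz inequality,
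$$D_I\ge e^{-Cn^2(\Delta+\log n)}\sum_\tau(Z^W_\tau)^2\ge e^{-Cn^2(\Delta+\log n)}\,2^{-n}(Z^W)^2.$$
Finally, $Z\le2^{n^2}Z^W$, because the physical weights are at most $1$. ∎

### 3.2 Change of measure

**Lemma 9.** *For each $I$, the number of stable edges $e\in W$ such that $\mathbf P_I(e,t)\ge\mathbf P^{\mathrm f}(e,t)+\alpha$ for some $t$ is at most $C(\beta,\varepsilon,\lambda)\,\Lambda$.*

*Proof.* Let $S$ be the set of these edges, and choose such a type $t_e$ for each $e\in S$. Let $\gamma=\min\{\alpha/2,\ x^2,\ \lambda x^2/2\}$. Multiply $\omega_e(t_e)$ by $1+\gamma$ for every $e\in S$, and call the resulting partition function $D_I^\gamma$. We bound it from both sides.

*Lower bound.* By Jensen's inequality and $\log(1+\gamma)\ge\gamma-\gamma^2/2$,
$$\log\frac{D_I^\gamma}{D_I}\ge\gamma\sum_{e\in S}\mathbf P_I(e,t_e)-\frac{\gamma^2}2|S|.\tag{4}$$

*Upper bound.* The modification multiplies $u_e$ in (2) by $1+\gamma\varphi_e(\sigma_e,\sigma'_e)$, where $\varphi_e$ does not depend on $\gamma$. Since $u_e\ge x^2$, we have $|\varphi_e|\le x^{-2}$. All the factors in (2) thus remain non-negative. Bounding $\sigma_A$ by $1$ and dropping the boundary constraint gives
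$$D_I^\gamma\le Z^2\,\mathbb E\exp\Big(\gamma\sum_{e\in S}\varphi_e\Big).\tag{5}$$
Here $\mathbb E$ is the expectation over two independent free Ising models on $\Gamma$. Applying (2) with a single modified edge and summing over $\tau$, with $A=\emptyset$, shows that $\mathbb E\varphi_e=\mathbf P^{\mathrm f}(e,t_e)$.

We next claim that for real numbers $y_e\in[-\lambda,\lambda]$,
$$\log\Big\langle\exp\sum_{e\in S}y_e\sigma_e\Big\rangle^{\mathrm f}_\Gamma\le\sum_{e\in S}y_e\langle\sigma_e\rangle^{\mathrm f}_\Gamma+\sum_{e\in S}|y_e|\delta_e.\tag{6}$$
The left side equals $\int_0^1\sum_ey_em_e(s)\,ds$, where $m_e(s)$ is the free expectation of $\sigma_e$ on $\Gamma$ with couplings $\beta+sy_{e'}$ on the edges $e'\in S$. Sending the couplings of the collar to $0$ and to $\infty$, GKS gives
$$\langle\sigma_e\rangle^{\mathrm f}_{W,\beta-\lambda}\le m_e(s)\le\langle\sigma_e\rangle^+_{W,\beta+\lambda}.\tag{7}$$
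Hence $|m_e(s)-m_e(0)|\le\delta_e$, which proves (6).

Write $\varphi_e=c_{0,e}+c_{1,e}(\sigma_e+\sigma'_e)+c_{2,e}\sigma_e\sigma'_e$, with coefficients bounded by $x^{-2}$. Apply (6) first to $\sigma$ with $\sigma'$ fixed, taking $y_e=\gamma(c_{1,e}+c_{2,e}\sigma'_e)$. Then apply it to $\sigma'$, taking $y_e=\gamma(c_{1,e}+c_{2,e}m_e(0))$. In both cases $|y_e|\le2\gamma x^{-2}\le\lambda$. Since the edges of $S$ are stable, we obtain
$$\log\mathbb E\exp\Big(\gamma\sum_{e\in S}\varphi_e\Big)\le\gamma\sum_{e\in S}\mathbb E\varphi_e+4\gamma x^{-2}\sum_{e\in S}\delta_e\le\gamma\sum_{e\in S}\mathbf P^{\mathrm f}(e,t_e)+\frac{\gamma\alpha}4|S|.\tag{8}$$

Combining (4), (5), (8) and Lemma 8 yields
$$\gamma\alpha|S|-\tfrac12\gamma^2|S|-\tfrac14\gamma\alpha|S|\le\Lambda.$$
As $\gamma\le\alpha/2$, this gives $|S|\le2\Lambda/(\gamma\alpha)$. ∎

*Proof of Theorem 2.* By Lemmas 8 and 9, the hypotheses of Proposition 6 hold for all stable edges, with at most $C(n^2+1)\Lambda$ exceptions. Let $e$ be a stable edge which is not an exception. For every $\tau$, Lemma 7, Proposition 6 and (7) give
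$$\langle\sigma_e\rangle^\tau_W\ge\langle\sigma_e\rangle^{\mathrm f}_\Gamma-4\varepsilon'\ge\langle\sigma_e\rangle^+_W-\delta_e-4\varepsilon'>\langle\sigma_e\rangle^+_W-\varepsilon.$$
So $e$ is not $\varepsilon$-sensitive. ∎

## 4 Regions with short boundary in the UIPQ

### 4.1 Encoding by a random word

Let $(X_i)_{i\in\mathbb Z}$ be i.i.d. letters, equal to $\mathtt D$ with probability $1/2$ and to each of $\mathtt U_{-1},\mathtt U_0,\mathtt U_1$ with probability $1/6$. We read this word as the contour of a labelled plane tree whose corners are indexed by $\mathbb Z$. The letter $X_i$ describes the step from corner $i-1$ to corner $i$. A letter $\mathtt U_a$ goes up a new edge, along which the label increases by $a$, and a letter $\mathtt D$ goes back down.

The height $\mathcal C_i$, with $\mathcal C_0=0$, is a two-sided simple random walk. Two corners $i\le j$ belong to the same vertex when $\mathcal C_i=\mathcal C_j=\min_{[i,j]}\mathcal C$. We denote the labels by $L$, with $L_0=0$.

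Cut the word at the record minima of $\mathcal C$, both forward and backward from $0$. This shows that the tree consists of a spine $v_0,v_1,\dots$, with $v_k$ at height $-k$, and of two independent critical geometric Galton–Watson trees attached to each $v_k$. The label increments along the edges are i.i.d. and uniform on $\{-1,0,1\}$.

Put $\operatorname{succ}(i)=\min\{j>i:L_j=L_i-1\}$, and let $e_i$ be an edge joining the vertices of the corners $i$ and $\operatorname{succ}(i)$. By Curien, Ménard and Miermont [CMM13, Theorem 1], the edges $(e_i)_{i\in\mathbb Z}$ form the UIPQ, rooted at $e_0$ with a uniform orientation.

Shifting the word only renumbers the edges. Birkhoff's theorem therefore applies to any bounded function of the shifted word, and in particular to bounded functions of $(Q,e_i)$.

### 4.2 The regions

Let $I_k=[i_k^-,i_k^+]$ be the set of corners of $v_0,\dots,v_k$ and of the trees attached to them. Then $i_k^\pm\to\pm\infty$, and $i_k^++1$ is the first positive time at which $\mathcal C$ hits $-k-1$. Set
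$$N_k=|I_k|,\qquad Y_k=L(v_k)-\min_{I_k}L,\qquad W_k^\circ=\{e_i:\ i\in I_k\}.$$

**Lemma 10.** *We have $|\partial W_k^\circ|\le2Y_k+2$. Moreover, $W_k^\circ$ is contained in a finite connected edge set $W_k$ with $|\partial W_k|\le2Y_k+2$, such that each vertex of $\partial W_k$ lies on the outer face of $W_k$ and is an endpoint of an edge of $W_k^\circ$.*

*Proof.* Labels change by at most $1$ at each step of the contour, and both ends of $I_k$ have label $L(v_k)$.

If $j<i_k^-$ and $\operatorname{succ}(j)\in I_k$, then $\operatorname{succ}(j)$ is the first corner of $I_k$ with its label, and this label lies in $[L(v_k)-Y_k,L(v_k)]$. There are $Y_k+1$ such corners.

If $i\in I_k$ and $\operatorname{succ}(i)\notin I_k$, then $\operatorname{succ}(i)$ is one of the $Y_k+1$ corners $c_m=\operatorname{succ}^m(i_k^+)$, $1\le m\le Y_k+1$. Each $c_m$ occurs, as the successor of the last corner of $I_k$ with label $L(v_k)-m+1$.

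The vertices of these $2Y_k+2$ corners contain $\partial W_k^\circ$. They still contain the boundary after we add the edges $e_{c_1},\dots,e_{c_{Y_k}}$. The enlarged set is connected, because the chain of successors of any corner of $I_k$ reaches some $c_m$.

Finally, add the finitely many edges of $Q$ lying in bounded faces of the enlarged set, and call the result $W_k$. This preserves connectedness and creates no new boundary vertex. All remaining edges of $Q$ lie in the outer face, so $\partial W_k$ lies on that face. ∎

### 4.3 Asymptotic properties

Let $H_k\ge0$ be the difference between $L(v_k)$ and the least label in the two trees attached to $v_k$. The $H_k$ are i.i.d. and independent of the labels on the spine. By the formula for labelled trees of [BDG03] (see also [CD06]),
$$\mathbb P(H_k\le y)=\Big(1-\frac2{(y+2)(y+3)}\Big)^2=1-\frac4{y^2}+O(y^{-3}).\tag{9}$$
The process $Y$ is a Markov chain, since
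$$Y_{k+1}=\max\{Y_k+L(v_{k+1})-L(v_k),\ H_{k+1}\}.\tag{10}$$
Apply the law of the iterated logarithm to the spine labels and to $\mathcal C$. Almost surely, for all large $k$,
$$\max_{j\le k}|L(v_j)|\le C\sqrt{k\log\log k},\qquad k^2\le C\,i_k^+\log\log i_k^+.\tag{11}$$

**Proposition 11.** *Let $\Delta_k$ be the largest degree in $Q$ of a vertex of $\partial W_k$. Almost surely,*
$$\liminf_{k\to\infty}\frac{|\partial W_k|^4\,(\Delta_k+\log|\partial W_k|)}{N_k}=0.$$

*Proof.* The degree of the root vertex of the UIPQ has an exponential tail [BC13, Proposition 9]. By stationarity and the Borel–Cantelli lemma, the endpoints of $e_i$ have degree at most $C\log|i|$ for all large $|i|$. Thus $\Delta_k\le C\log N_k$ for large $k$. As $Y_k\le N_k$, it suffices by Lemma 10 to show that
$$\liminf_{k\to\infty}\,(Y_k+1)^4\log N_k/N_k=0.$$

*The probability of a dip.* Let $F(y)=y^{-7/2}$. By (9) and (10),
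$$\mathbb E[F(Y_{k+1})\mid Y_k=y]\ge\frac13\sum_{a=-1}^1\mathbb P(H_1\le y+a)F(y+a)=F(y)\Big(1+\frac{21/4-4}{y^2}+O(y^{-3})\Big).$$
So $F(Y_k)$ is a submartingale as long as $Y_k$ is large. The chain decreases by at most $1$ per step. For large $y$, put $z(y)=\lceil y/(\log y)^{4/15}\rceil$. By optional stopping, the chain started at $y$ hits $z(y)$ before entering $[2y,\infty)$ with probability at least
$$\frac{F(y)-F(2y)}{F(z(y))}\ge c\,(\log y)^{-14/15}.\tag{12}$$

*There are infinitely many dips.* Let $T_1$ be the first time at which $Y$ exceeds a large constant. Given $T_j$, put $y_j=Y_{T_j}$, and let $T_{j+1}$ be the first later time at which $Y\ge2y_j$. Given the past up to time $T_j$, the mean of $T_{j+1}-T_j$ is at most $1/\mathbb P(H_1\ge2y_j)$. Also $y_{j+1}\le\max\{2y_j,H_{T_{j+1}}\}$. The conditional probability that $y_{j+1}>2jy_j$ is therefore at most
$$\mathbb P(H_1>2jy_j)\big/\mathbb P(H_1\ge2y_j)\le Cj^{-2}.$$
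Hence $\log y_j=O(j\log j)$ almost surely, and $\sum_j(\log y_j)^{-14/15}=\infty$. By (12) and the conditional Borel–Cantelli lemma, for infinitely many $j$ there is $k\in(T_j,T_{j+1})$ with $Y_k=z(y_j)$.

*The volume at a dip.* For such $j$ and $k$, (10) gives $L(v_{T_j})-L(v_k)\ge y_j-z(y_j)\ge y_j/2$. By (11),
$$y_j^4\le Ck^2(\log\log k)^2\le CN_k(\log\log N_k)^3.$$
The function $y\mapsto y^4/(\log y)^{16/15}$ is increasing for large $y$. Consequently,
$$\frac{(Y_k+1)^4\log N_k}{N_k}\le C\,\frac{(\log\log N_k)^3}{(\log N_k)^{1/15}},$$
which tends to $0$. ∎

## 5 The free and plus energies

**Proposition 12.** *Fix $\beta>0$. Almost surely, $g(e):=\langle\sigma_e\rangle^+-\langle\sigma_e\rangle^{\mathrm f}$ vanishes for every edge $e$ of $Q$.*

*Proof.* We first extract independent random couplings from the map. We then show that a positive value of $\mathbb E\,g(e_0)$ would make a boundary free energy fluctuate more than the size of the boundary allows.

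*Independent couplings.* Erase all occurrences of the factor $\mathtt U_1\mathtt D$ in $X_1X_2\cdots$, and write
$$X_1X_2\cdots=(\mathtt U_1\mathtt D)^{m_0}X'_1(\mathtt U_1\mathtt D)^{m_1}X'_2\cdots.$$
Put $X'_j=X_j$ for $j\le0$, and let $\mathcal G$ be the $\sigma$-field generated by $X'$. The only constraint on the $m_j$ is that $m_j\ge1$ whenever $j\ge1$ and $X'_jX'_{j+1}=\mathtt U_1\mathtt D$. Each erased factor has probability $1/12$. So, given $\mathcal G$, the $m_j$ are independent geometric variables of ratio $1/12$, started from $0$ or from $1$.

The word $X'$ encodes a labelled tree with the same spine and the same $Y_k$, and a graph $Q'$ with edges $e'_j$. Inserting $\mathtt U_1\mathtt D$ at a corner of label $l$ replaces it by three consecutive corners with labels $l,l+1,l$. The two outer corners have the same successor. The middle corner is a new leaf, and it is the successor of no corner.

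Thus $Q$ is obtained from $Q'$ by replacing each $e'_j$, $j\ge0$, with $1+m_j$ parallel edges and adding $m_j$ pendant edges. On a pendant edge $g=0$, since both expectations equal $\tanh\beta$. Summing out the pendant spins leaves the Ising model on $Q'$ with couplings $\beta(1+m_j)$ for $j\ge0$ and $\beta$ for $j<0$.

*A boundary free energy.* Let $[i_k^-,j_k]$ be the analogue of $I_k$ for $X'$, and let $W'=\{e'_j:\ i_k^-\le j\le j_k\}$. Then $j_k$ and $W'$ are $\mathcal G$-measurable, and $|\partial W'|\le2Y_k+2$ by Lemma 10. Let $\Phi$ be the logarithm of the probability, under the free measure on $W'$, that all spins on $\partial W'$ are equal. By GKS this probability satisfies
$$e^\Phi=2^{1-|\partial W'|}\sum_{A\subset\partial W',\ |A|\text{ even}}\langle\sigma_A\rangle^{\mathrm f}_{W'}\ge2^{1-|\partial W'|}.$$
Hence $|\Phi|\le2Y_k+2$.

For $0\le j\le j_k$, raising $m_j$ by one changes $\Phi$ by
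$$\nabla_j\Phi=\log\frac{1+\tanh\beta\,\langle\sigma_{e'_j}\rangle^+_{W'}}{1+\tanh\beta\,\langle\sigma_{e'_j}\rangle^{\mathrm f}_{W'}}\ge\frac{\tanh\beta}4\,g(e'_j).\tag{13}$$
Here we used the monotonicity of both expectations in the domain.

*Fluctuations.* If $m$ is geometric on $\{0,1,\dots\}$ with ratio $1/12$ and $f$ is bounded, summation by parts gives
$$\operatorname{Cov}(m,f(m))=\tfrac1{11}\,\mathbb E\big[(m+1)(f(m+1)-f(m))\big].$$
For non-decreasing $f$ and either starting point, the covariance is therefore at least $\frac1{22}\mathbb E[(m+1)(f(m+1)-f(m))]$. Also, $\operatorname{Var}m\le1$, and
$$\sum_{i=0}^{i_k^+}g(e_i)=\sum_{j=0}^{j_k}(1+m_j)\,g(e'_j).$$
By (13) and the Cauchy–Schwarz inequality,
$$\frac{\tanh\beta}{88}\,\mathbb E\Big[\sum_{i=0}^{i_k^+}g(e_i)\,\Big|\,\mathcal G\Big]\le\operatorname{Cov}\Big(\sum_{j=0}^{j_k}m_j,\ \Phi\,\Big|\,\mathcal G\Big)\le(2Y_k+2)\sqrt{j_k+1}.\tag{14}$$

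We have $Y_k\le2\max_{j\le k}|L(v_j)|+\max_{j\le k}H_j$. By (9) and (11), $Y_k\le k^{2/3}$ with probability tending to $1$. The law of large numbers gives $j_k/i_k^+\to5/6$, so $j_k\ge k^{3/2}$ for large $k$ by (11). Thus $Y_k/\sqrt{j_k}\to0$ in probability.

Since $j_k\le i_k^+$, (14) shows that the average of $g(e_i)$ over $0\le i\le i_k^+$ tends to $0$ in probability. By Birkhoff's theorem, this average converges to $\mathbb E\,g(e_0)$. As $g\ge0$, stationarity completes the proof. ∎

## 6 Classification of the Gibbs states

*Proof of Theorem 1.* For an edge $e$ of $Q$, define
$$\psi(e)=\sup_{W\ni e}\ \min_{\tau\in\{\pm1\}^{\partial W}}\langle\sigma_e\rangle^\tau_W,$$
where $W$ ranges over finite edge sets. Every Gibbs state $\mu$ satisfies $\psi(e)\le\langle\sigma_e\rangle_\mu\le\langle\sigma_e\rangle^+$.

**All Gibbs states have the same energy.** Fix $\varepsilon\in(0,1)$, and call $e$ *bad* if $\psi(e)\le\langle\sigma_e\rangle^+-\varepsilon$. A bad edge is $\varepsilon$-sensitive in every finite $W$ that contains it.

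Let $U_{i,R}=\{e_j:\ |j-i|\le R\}$, and set
$$\delta_i^{R,\lambda}=\langle\sigma_{e_i}\rangle^+_{U_{i,R},\beta+\lambda}-\langle\sigma_{e_i}\rangle^{\mathrm f}_{U_{i,R},\beta-\lambda}.$$
This quantity decreases as $R\uparrow\infty$ and as $\lambda\downarrow0$. Letting first $\lambda\downarrow0$ shows that its infimum is $g(e_i)$, which is $0$ by Proposition 12. Given $\varrho>0$, we can therefore choose $R$ and $\lambda$ such that
$$\mathbb P(\delta_0^{R,\lambda}>\kappa\varepsilon^2)\le\varrho.$$

Apply Theorem 2 to $W_k$ with $B=\partial W_k$. If $|\partial W_k|=1$, no edge is sensitive, by spin-flip symmetry. For all but $2R$ indices $i\in I_k$ we have $U_{i,R}\subset W_k$, and then $\delta_{e_i}\le\delta_i^{R,\lambda}$ by GKS. Hence
$$\#\{i\in I_k:\ e_i\text{ is bad}\}\le2R+\#\{i\in I_k:\ \delta_i^{R,\lambda}>\kappa\varepsilon^2\}+C|\partial W_k|^4(\Delta_k+\log|\partial W_k|).$$

Divide by $N_k$. By Birkhoff's theorem, the two counts divided by $N_k$ converge almost surely along the whole sequence $k\to\infty$. Along the random subsequence given by Proposition 11, the last term divided by $N_k$ tends to $0$. We conclude that $\mathbb P(e_0\text{ is bad})\le\varrho$.

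Since $\varrho$ and $\varepsilon$ are arbitrary, stationarity shows that almost surely
$$\langle\sigma_e\rangle_\mu=\langle\sigma_e\rangle^+\qquad\text{for every edge }e\text{ and every Gibbs state }\mu.\tag{15}$$

**From the energy to the state.** Lebowitz's inequality [Leb77] states that, for a finite graph $W$, a boundary condition $\tau$ and vertex sets $A,A'$,
$$\langle\sigma_A\sigma_{A'}\rangle^+_W-\langle\sigma_A\sigma_{A'}\rangle^\tau_W\ge\big|\langle\sigma_A\rangle^+_W\langle\sigma_{A'}\rangle^\tau_W-\langle\sigma_A\rangle^\tau_W\langle\sigma_{A'}\rangle^+_W\big|.$$
Averaging over $\tau$ and letting $W$ exhaust $Q$ gives the same inequality for $\mu^+$ and any Gibbs state $\mu$.

Take $A'=A\,\triangle\,\{u,v\}$, where $uv$ is an edge. The left side vanishes by (15), so
$$\langle\sigma_A\rangle^+\langle\sigma_{A'}\rangle_\mu=\langle\sigma_A\rangle_\mu\langle\sigma_{A'}\rangle^+.\tag{16}$$

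Since $Q$ is connected, any two finite vertex sets of the same parity are linked by such moves, and GKS gives $\langle\sigma_A\rangle^+>0$ whenever $|A|$ is even. Starting from $A=\emptyset$, (16) shows that $\langle\sigma_A\rangle_\mu=\langle\sigma_A\rangle^+$ for all even $A$.

By GKS again, the odd correlations of $\mu^+$ are either all zero or all positive. In the first case those of $\mu$ vanish too, and we set $r=0$. In the second case, (16) shows that $\langle\sigma_A\rangle_\mu/\langle\sigma_A\rangle^+$ takes a single value $r\in[-1,1]$ on odd sets. In both cases $\mu$ has the same correlations as
$$\tfrac{1+r}2\,\mu^++\tfrac{1-r}2\,\mu^-,$$
and the two measures coincide. ∎
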